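\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
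\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sset}{\mathit{s}\mathcal S\!\mathit{et}}
\newcommand{\ltens}{\mathbin{\hat\otimes}}
\newcommand{\llim}{\widehat{\lim}{}}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\lHom}{\widehat{\Hom}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Functorial factorizations for a bicomplete $(\infty,1)$-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a locally small $(\infty,1)$-category is presented by a model category with functorial factorizations if and only if it is complete and cocomplete. No presentability or exactness hypothesis is needed, and the model category can be taken to be simplicial. The proof has two parts. We first give a criterion under which the factorizations of a simplicial model category can be made functorial; it involves only the underlying simplicial category and the cofibrations, and applies for instance to Bousfield localizations at proper classes of maps. We then construct, for any complete and cocomplete $(\infty,1)$-category, a model that meets the criterion.
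\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In Quillen's definition of a model category \cite{Qu}, every map is required to admit two factorizations. The standard modern references \cite{Ho,Hi} ask for more: the factorizations must be given by functors. Cofibrant and fibrant replacements, framings, mapping spaces and homotopy limits are then strict functors, which can be applied to diagrams of any shape and size. For cofibrantly generated model categories the stronger axiom is supplied by the small object argument. Beyond that setting it is a serious requirement, since it calls for a proper class of strictly compatible choices.

The purpose of this paper is to determine which $(\infty,1)$-categories are presented by a model category in this stronger sense.

\subsection*{Models for an $(\infty,1)$-category}
The $(\infty,1)$-category obtained from a model category by inverting its weak equivalences is locally small, complete and cocomplete \cite{DK,BHH}. The question of whether the converse holds is recorded, for instance, in Antol\'in Camarena's survey \cite{AC}.

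The answer is positive for presentable $(\infty,1)$-categories, and hence for their opposites: by work of Simpson, Dugger and Lurie \cite{Si,Du,HTT}, sharpened by Pavlov \cite{Pa}, they correspond to combinatorial model categories. Without presentability, Szumi\l{}o \cite{Sz} showed that cocomplete quasi-categories are presented by cofibration categories, which carry half of the structure. Model structures are also known for several non-presentable families, such as pro-categories \cite{BHH}, categories of small functors \cite{CD}, and some of their localizations \cite{CR,BC}. These are the situations in which functoriality becomes a problem. Chorny's generalized small object argument \cite{Ch} is not functorial in general, the factorizations in \cite{CD,BC} are not constructed functorially, and functorial factorizations for pro-categories \cite{BS} and for Hurewicz-type model structures \cite{BR} each required a separate method.

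Our main result, which will appear as Theorem~\ref{main}, treats all cases at once.

\begin{thmA}
A quasi-category is presented by a model category with functorial factorizations if and only if it is locally small, complete and cocomplete. In this case the model category can be taken to be simplicial.
\end{thmA}

In particular, every model category presents the same $(\infty,1)$-category as a simplicial one with functorial factorizations.

\subsection*{Making factorizations functorial}
Factorizations in a simplicial model category are unique up to coherent homotopy, so making them functorial is a rectification problem. It is indexed by a large category, however, and we will see in Example~\ref{nonrect} that large diagrams of spaces cannot always be rectified. We overcome this when every object has only a small set of regular subobjects, in which case the category is called \emph{regularly well-powered}. We also need the cofibrations to admit a small object argument in categories of diagrams, a condition that we call having \emph{enough cells}. The following will appear as Theorem~\ref{criterion}.

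\begin{thmB}
A regularly well-powered simplicial model category with enough cells has functorial factorizations.
\end{thmB}

Nothing is assumed about the trivial cofibrations, and we obtain the following as Corollary~\ref{localizations}.

\begin{thmC}
A simplicial model structure on a locally presentable category whose cofibrations are generated by a set has functorial factorizations. This applies to any simplicial left Bousfield localization of a combinatorial simplicial model category, even at a proper class of maps.
\end{thmC}

\subsection*{Constructing a well-powered model}
Theorem A is reduced in this way to the following statement, which combines Theorem~\ref{model} with Propositions~\ref{wellpowered} and~\ref{enough}.

\begin{thmD}
Every locally small, complete and cocomplete quasi-category $\cC$ is presented by a regularly well-powered simplicial model category with enough cells.
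\end{thmD}

We first embed $\cC$ into the homotopy theory of diagrams on a large ordinary category of \emph{probes}, all of whose maps are monomorphisms. The diagrams that preserve monomorphisms and are generated by a small set of probes form a complete, cocomplete and regularly well-powered category.

We would like to localize this category onto $\cC$, and the difficulty is to factor a map whose target is not local. The natural candidate is the tower of iterated pullbacks that Cassidy, H\'ebert and Kelly \cite{CHK} associate with a reflection, but the tower has no reason to converge. We therefore enlarge the category by new generators, attached in the style of Reedy, whose effect is to give the limit of the tower the correct homotopy type. Doing so for all maps produces the model category. To keep it well-powered we need the maps in the towers to be epimorphisms, and for this reason we enrich over a model of spaces in which all fibrations are surjective.

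\subsection*{Conventions}
We fix a strongly inaccessible cardinal $\kappa$, and \emph{small} means of size less than $\kappa$. Categories and quasi-categories to be presented have size at most $\kappa$. Ordinals and cardinals are small unless otherwise specified. Model categories are locally small and have all small limits and colimits; their factorizations are not assumed to be functorial unless we say so.

A model category \emph{presents} its localization at the weak equivalences. For a simplicial model category $\cM$, this localization is the homotopy coherent nerve $\mathfrak N[\cM^\circ]$ of the full subcategory of bifibrant objects \cite{DK}. We write $\cS$ for the quasi-category of small spaces and suppress nerves of ordinary categories.

We write $\lim^UF$ for the limit of $F$ weighted by $U$. Leibniz constructions carry a hat: $j\ltens u$ is the pushout-tensor, $\lHom(j,p)$ is the pullback-hom, and for $u\colon U\to U'$ and $q\colon E\to Y$ we write
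\[\llim^uq\colon \lim{}^{U'}E\to\lim{}^{U'}Y\times_{\lim^UY}\lim{}^UE.\]

\section{A criterion for functoriality}

The aim of this section is to prove Theorem B. The factorization functor will be built along an increasing chain of small subcategories of the category of arrows. At each step we arrange that its left and right Kan extensions are well behaved, which is what makes the next step possible.

We start by showing that some hypothesis on the indexing category is needed for rectification. The example combines Isbell's counting argument \cite{Is} with the groups used by Freyd in \cite{Fr}.

\begin{ex}\label{nonrect}
Fix a prime $p$. By \cite{Fr} there are small abelian groups $H_\alpha$, for $\alpha<\kappa$, with elements $t_\alpha$ of order $p$, such that for $\beta<\alpha$ every homomorphism $H_\alpha\to H_\beta$ kills $t_\alpha$. Let $\cJ$ be generated by arrows $x_\alpha\to a\to y_\beta$ and $x_\alpha\to b\to y_\beta$, subject to the relation that the two composites agree when $\alpha=\beta$. There is a functor $\cJ\to\cS$ that sends $b$ to a point, $a\to y_\beta$ to the map $K(\mathbb Z/p,2)\to K(H_\beta,2)$ given by $t_\beta$, and the commuting squares to homotopy pullbacks. For $\beta<\alpha$ the composite $x_\alpha\to a\to y_\beta$ is sent to an essential map, since a nullhomotopy would give a homomorphism taking $t_\alpha$ to $t_\beta$.

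This functor is not equivalent to a strict functor $F$ with values in small simplicial sets. Indeed, $F(x_\alpha)$ and $F(x_\beta)$ would have the same image in $F(a)\times F(b)$ for some $\beta<\alpha$, and then $F(x_\alpha)\to F(a)\to F(y_\beta)$ would factor through $F(b)$.
\end{ex}

\subsection{Cells in a category of diagrams}
Throughout this section $\cM$ is a simplicial model category.

\begin{defn}
Let $\cJ$ be a small category and $\cJ_0$ a full subcategory. A \emph{$(\cJ,\cJ_0)$-cell} is a map $k\ltens u$ of $\cM^{\cJ}$, where $k$ is a cofibration of $\cM$ and $u$ is a monomorphism of $\sset^{\cJ}$ that is invertible on $\cJ_0$. A \emph{$(\cJ,\cJ_0)$-complex} is a transfinite composite of pushouts of such cells.

We say that $\cM$ \emph{has enough cells} if, for every pair $(\cJ,\cJ_0)$, every map of $\cM^{\cJ}$ factors as a $(\cJ,\cJ_0)$-complex followed by a map with the right lifting property against all $(\cJ,\cJ_0)$-cells.
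\end{defn}

Note that a $(\cJ,\cJ_0)$-complex is an objectwise cofibration and is invertible on $\cJ_0$.

\begin{rmk}\label{generators}
Let $\cU(\cJ,\cJ_0)$ be the small set of those monomorphisms of $\sset^{\cJ}$ that are invertible on $\cJ_0$ and whose target is a quotient of some $\Delta[n]\times\cJ(x,-)$. By adding one simplex at a time, we see that every monomorphism invertible on $\cJ_0$ is a transfinite composite of pushouts of maps in $\cU(\cJ,\cJ_0)$.
\end{rmk}

In the next two lemmas we compare a strict limit or colimit with its homotopy version by means of a mapping cylinder of weights.

\begin{lem}\label{filteredcolim}
Let $\cK$ be a small filtered category and $j$ a $(\cK,\varnothing)$-complex. Then $\colim j$ is a cofibration, which is trivial if $j$ is an objectwise weak equivalence.
\end{lem}

\begin{proof}
The first claim holds because $\colim(k\ltens u)\cong k\ltens\colim u$, and $\colim u$ is a monomorphism.

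For the second, let $H=N(-/\cK)\colon\cK^{\op}\to\sset$ be the weight for homotopy colimits, and let $w\colon H\to H^c$ be its inclusion into the objectwise cone $(H\times\Delta[1])/(H\times\{1\})$. For $U$ in $\sset^{\cK}$, the weighted colimit $H^c\otimes_{\cK}U$ is the mapping cylinder of $\hocolim U\to\colim U$, and the latter map is a weak equivalence because $\cK$ is filtered. Both $\hocolim$ and $\colim$ preserve monomorphisms, so $w\ltens_{\cK}u$ is a trivial cofibration for every monomorphism $u$. Hence $w\ltens_{\cK}(k\ltens u)\cong k\ltens(w\ltens_{\cK}u)$ is a trivial cofibration for every cell, and so is $w\ltens_{\cK}j$.

Since $H$ is projectively cofibrant and $j$ is an objectwise trivial cofibration, $H\otimes_{\cK}j$ is a trivial cofibration. The map $H^c\otimes_{\cK}j$ is a pushout of $H\otimes_{\cK}j$ followed by $w\ltens_{\cK}j$, so it is a trivial cofibration too. The cone point exhibits the terminal weight as a retract of $H^c$, and thus $\colim j$ as a retract of $H^c\otimes_{\cK}j$.
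\end{proof}

We call a map of $\cM^{\cJ}$ an \emph{injective fibration} if it has the right lifting property against all objectwise trivial cofibrations.

\begin{lem}\label{flatlim}
Let $q$ be an injective fibration in $\cM^{\cJ}$.
\begin{enumerate}
\item For every monomorphism $u$ of $\sset^{\cJ}$, the map $\llim^uq$ is a fibration. It is trivial if $u$ is an objectwise weak equivalence.
\item If $U$ is a filtered colimit of representables $\cJ(x,-)$ for which $q_x$ is a trivial fibration, then $\lim^Uq$ is a trivial fibration.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by adjunction. For (2), let $U'$ be the homotopy colimit of the same diagram of representables. It is built from cells $(\partial\Delta[n]\to\Delta[n])\times\cJ(x,-)$ with $q_x$ a trivial fibration, so $\lim^{U'}q$ is a trivial fibration. Let $U''$ be the mapping cylinder of the objectwise weak equivalence $U'\to U$. Applying (1) to $U'\to U''$, we see that $\lim^{U''}q$ is a trivial fibration. Finally, $U$ is a retract of $U''$.
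\end{proof}

We also need a supply of injective fibrations. The proof of the following is postponed until the appendix.

\begin{prop}\label{injective}
For any small category $\cJ$, every map of $\cM^{\cJ}$ factors as an objectwise weak equivalence followed by an injective fibration.
\end{prop}

\subsection{Extending a factorization}
Let $\cI$ be a skeleton of the category of arrows of $\cM$. We call a small full subcategory of $\cI$ \emph{closed} if it is closed under finite limits, finite colimits and regular subobjects. Let $(\cL,\cR)$ be either of the two weak factorization systems of $\cM$.

\begin{prop}\label{step}
Assume that $\cM$ has enough cells. Let $e\colon\cJ\to\cI$ be the inclusion of a closed subcategory, and let $\cJ_0\subset\cJ$ be closed or empty. Every map $X\to Y$ of $\cM^{\cJ}$ that is invertible on $\cJ_0$ factors as
\[X\xrightarrow{\ l\ }Z\xrightarrow{\ r\ }Y,\]
where $l$ and $r$ are invertible on $\cJ_0$, the left Kan extension $e_!l$ is objectwise in $\cL$, and the right Kan extension $e_*r$ is objectwise in $\cR$.
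\end{prop}

\begin{proof}
Denote by $i\colon\cJ_0\to\cJ$ the inclusion. For $f$ in $\cI$ put $h_f:=\cI(f,e-)$, so that $(e_*F)(f)=\lim^{h_f}F$, and put
\[h_f^0:=i_!i^*h_f=\colim_{f\to m,\ m\in\cJ_0}\cJ(m,-).\]
This colimit is filtered or empty. The counit $u_f\colon h_f^0\to h_f$ is invertible on $\cJ_0$, and it is a monomorphism. Indeed, if two composites $f\to m\to g$ and $f\to m'\to g$ agree, they are identified through $m\times_gm'$, which lies in $\cJ_0$ as a regular subobject of $m\times m'$. We make two observations.
\begin{itemize}
\item[(a)] If $l$ is a $(\cJ,\cJ_0)$-complex, then $e_!l$ is an objectwise cofibration, which is objectwise trivial if $l$ is. This is Lemma~\ref{filteredcolim} for the filtered categories $\cJ/f$.
\item[(b)] If $r$ is invertible on $\cJ_0$ and lifts against all $(\cJ,\cJ_0)$-cells, then $e_*r$, and in particular $r$, is an objectwise trivial fibration. Indeed, $\lim^{h^0_f}r$ is invertible, so $\lim^{h_f}r\cong\llim^{u_f}r$, and this map lifts against all cofibrations.
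\end{itemize}
If $\cL$ is the class of cofibrations, the factorization provided by the hypothesis is therefore as desired.

Suppose now that $\cL$ is the class of trivial cofibrations. By Proposition~\ref{injective}, factor the given map as an objectwise weak equivalence $X\to E$ followed by an injective fibration $q\colon E\to Y$. On $\cJ_0$ the map $q$ is an objectwise trivial fibration, and it has the section $i^*Y\cong i^*X\to i^*E$. Put
\[E^0:=Y\times_{i_*i^*Y}i_*i^*E.\]
Then $q$ factors as $E\to E^0\to Y$, and the section determines a section $s\colon Y\to E^0$. Let $E':=E\times_{E^0}Y$ be the pullback along $s$. The two maps $X\to E^0$ through $E$ and through $Y$ lie over $Y$ and agree on $\cJ_0$, so they are equal. We obtain a map $X\to E'$, which is invertible on $\cJ_0$.

For any $f$ in $\cI$, the functor $\lim^{h_f}$ takes $E\to E^0$ to $\llim^{u_f}q$, and takes $E^0\to Y$ to a pullback of $\lim^{h_f^0}q$. By Lemma~\ref{flatlim}, the former is a fibration and the latter is a trivial fibration. It follows that $e_*E'\to e_*Y$ is an objectwise fibration. For $f$ in $\cJ$, where $\lim^{h_f}$ is evaluation at $f$, it also follows that $s_f$ is a weak equivalence between fibrant objects of $\cM/Y(f)$. Its pullback $E'(f)\to E(f)$ along a fibration is then a weak equivalence \cite[Proposition 13.1.2]{Hi}. Thus $X\to E'$ is an objectwise weak equivalence.

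Finally, factor $X\to E'$ as a $(\cJ,\cJ_0)$-complex $l\colon X\to Z$ followed by a map that lifts against all $(\cJ,\cJ_0)$-cells. By (b), $e_*Z\to e_*E'$ is an objectwise trivial fibration, and so $l$ is an objectwise weak equivalence. We conclude by (a), taking for $r$ the composite $Z\to E'\to Y$.
\end{proof}

\begin{thm}\label{criterion}
If $\cM$ is regularly well-powered and has enough cells, then both of its weak factorization systems admit functorial factorizations.
\end{thm}

\begin{proof}
The category $\cI$ is regularly well-powered, so each small set of its objects lies in a closed subcategory. We can therefore write $\cI$ as the union of a continuous chain $(\cI_\alpha)_{\alpha<\kappa}$, where $\cI_0$ is empty and $\cI_\alpha$ is closed for $\alpha>0$. Starting from the source and target functors $X_0,Y_0\colon\cI\to\cM$, we construct functors and natural transformations
\[X_0\to X_1\to\dots\to X_\alpha\to\dots\to Y_\alpha\to\dots\to Y_1\to Y_0\]
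such that $X_0\to X_\alpha$ is objectwise in $\cL$, $Y_\alpha\to Y_0$ is objectwise in $\cR$, and all the maps between $X_\alpha$ and $Y_\alpha$ are invertible on $\cI_\alpha$.

At limit ordinals we take the colimit of the $X_\alpha$ and the limit of the $Y_\alpha$. At a successor, we apply Proposition~\ref{step} with $\cJ=\cI_{\alpha+1}$ and $\cJ_0=\cI_\alpha$ to obtain $e^*X_\alpha\to Z\to e^*Y_\alpha$, and we put
\[X_{\alpha+1}:=X_\alpha\amalg_{e_!e^*X_\alpha}e_!Z\quad\text{and}\quad Y_{\alpha+1}:=Y_\alpha\times_{e_*e^*Y_\alpha}e_*Z.\]
The map $X_\alpha\to X_{\alpha+1}$ is a pushout of $e_!l$, and $Y_{\alpha+1}\to Y_\alpha$ is a pullback of $e_*r$. The map $X_\alpha\to Y_\alpha$, the adjoints of $l$ and $r$, and the canonical map $e_!Z\to e_*Z$ assemble to a map $X_{\alpha+1}\to Y_{\alpha+1}$, which restricts to the identity of $Z$ on $\cI_{\alpha+1}$. This completes the recursion.

For each $f$ the sequence $X_\alpha(f)$ is eventually constant, and its eventual value is the desired functorial factorization.
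\end{proof}

\begin{cor}\label{localizations}
A simplicial model structure on a locally presentable category whose cofibrations are generated by a set has functorial factorizations.
\end{cor}

\begin{proof}
Locally presentable categories are well-powered. By Remark~\ref{generators}, the small object argument for the maps $k\ltens u$, with $k$ a generating cofibration and $u$ in $\cU(\cJ,\cJ_0)$, shows that there are enough cells.
\end{proof}

\section{Separated diagrams on probes}

From now on $\cC$ is a locally small, complete and cocomplete quasi-category. In this section we realize $\cC$ inside a strict category of diagrams, which will be the first layer of the model category.

\subsection{A model of spaces with surjective fibrations}
Let $G$ be the group of order two, and let $\cV$ be the cartesian closed category of small simplicial sets with a $G$-action. Simplicial sets are regarded as objects of $\cV$ with the trivial action.

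\begin{prop}\label{V}
There is a left proper, combinatorial, cartesian model structure on $\cV$ in which the cofibrations are the monomorphisms, $f$ is a weak equivalence if $f^G$ is one, and $f$ is a fibration if $f^G$ is a Kan fibration and the underlying map of $f$ is a trivial Kan fibration. In particular, fibrations are surjective. Fibrations and weak equivalences are closed under filtered colimits, and $(-)^G\colon\cV\to\sset$ is a right Quillen equivalence.
\end{prop}

\begin{proof}
The monomorphisms are generated by the maps $\partial\Delta[n]\to\Delta[n]$ and $G\times\partial\Delta[n]\to G\times\Delta[n]$, and the maps lifting against these are exactly the fibrations that are weak equivalences. The fibrations are the maps lifting against the horn inclusions and the maps $G\times\partial\Delta[n]\to G\times\Delta[n]$. Fixed points commute with products, filtered colimits and pushouts along monomorphisms. Hence cell complexes on the second set of maps are weak equivalences, the recognition theorem \cite[Theorem 2.1.19]{Ho} applies, and the remaining claims follow from those for simplicial sets.
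\end{proof}

In a $\cV$-category we write $\Hom(X,Y)$ for the hom object, and $\Map(X,Y):=\Hom(X,Y)^G$ for the resulting simplicial enrichment.

\subsection{The category of probes}
We may assume that $\cC$ is minimal, so that any small set of objects spans a small simplicial set \cite[\S5.4.1]{HTT}. We write $|U|$ for the number of simplices of $U$.

\begin{notn}
We choose recursively an increasing chain of small full subcategories $(\cC_\beta)_{\beta<\kappa}$ with union $\cC$, and a strictly increasing sequence of infinite cardinals $\chi_\beta\ge|\cC_\beta|+|\beta|$, with the following property: if $\gamma<\beta$ and $|U|\le\chi_\gamma$, every diagram $U\to\cC_\gamma$ has a limit in $\cC$ that lies in $\cC_\beta$. We put $\cC_{<\alpha}:=\bigcup_{\beta<\alpha}\cC_\beta$.

Let $T_\beta$ be the simplicial set built by induction on $n\ge0$ by attaching $\chi_\beta$ new $n$-simplices along every map from $\partial\Delta[n]$. It is a contractible Kan complex with $|T_\beta|=\chi_\beta$.
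\end{notn}

\begin{rmk}\label{generic}
Let $U\subset U'$ with $|U'|<\chi_\beta$. By induction on the dimension, any map $U\to T_\beta$ extends to $U'$ in such a way that the non-degenerate simplices outside $U$ go to pairwise distinct non-degenerate simplices outside the image of $U$. By the Eilenberg--Zilber lemma, two distinct simplices that are identified by this extension both lie in $U$.
\end{rmk}

\begin{defn}
A \emph{probe of rank $\beta$} is a simplicial set over $\cC$ of the form $E=K\times T_\beta$, where $K\to\cC_\beta$ is a left fibration, $K$ has an initial vertex, and $|K|\le\chi_\beta$. Let $\cP$ be a skeleton of the category of probes and \emph{monomorphisms} over $\cC$, and let $\cP_\alpha$ be the small full subcategory of probes of rank less than $\alpha$.
\end{defn}

For the rest of the paper, $\alpha$ and $\alpha'$ denote uncountable regular cardinals.

\begin{prop}\label{filtered}
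For every probe $E$, the category $\cP_\alpha/E$ is an $\alpha$-filtered preorder. If $E$ has rank at least $\alpha$, the union of the images of its objects is $E\times_{\cC}\cC_{<\alpha}$.
\end{prop}

\begin{proof}
It is a preorder because all maps are monomorphisms, and it has a terminal object if $E$ lies in $\cP_\alpha$. So let $E=K\times T_\beta$ with $\beta\ge\alpha$. Both claims follow once we show that, for $\gamma<\alpha$, any simplicial subset $U\subset E$ lying over $\cC_\gamma$ with $|U|\le\chi_\gamma$ is contained in the image of a probe of rank $\gamma+1$.

Let $b$ in $\cC_{\gamma+1}$ be a limit of $U\to\cC$, and put $E':=(\cC_{\gamma+1})_{b/}\times T_{\gamma+1}$. The limit cone and an injection $U\to T_{\gamma+1}$ define a monomorphism $U\to E'$ over $\cC$. If the initial vertex of $K$ lies over $c$, then $K\to\cC_\beta$ is classified by $\Map_{\cC}(c,-)$. The restriction map $\Map_{/\cC_\beta}(E',K)\to\Map_{/\cC_\beta}(U,K)$ is therefore a Kan fibration that models the equivalence
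\[\Map_{\cC}(c,b)\to\lim{}_{u\in U}\Map_{\cC}(c,u).\]
Hence $U\to K$ extends to $E'$. We extend $U\to T_\beta$ to $E'$ as in Remark~\ref{generic}. The resulting map $E'\to E$ is a monomorphism whose image contains $U$.
\end{proof}

Recall that, for a simplicial set $U$ over $\cC$, the fiber over $d$ of a covariant fibrant replacement of $U$ is naturally weakly equivalent to $U_{/d}:=U\times_{\cC}\cC_{/d}$; see \cite[\S4.4]{Ci}. A probe has an initial vertex, so its covariant fibrant replacement is corepresentable. We thus obtain a functor $\pi\colon\cP^{\op}\to\cC$, which sends a probe to the image of its initial vertex, and a functor
\[\rho\colon\cC\to\Fun(\cP,\cS),\qquad\rho(d)(E):=\Map_{\cC}(\pi E,d)\simeq E_{/d}.\]

\begin{prop}\label{ff}
If $d$ lies in $\cC_{<\alpha}$, then $\rho(d)$ is the left Kan extension of its restriction to $\cP_\alpha$. Moreover, $\rho$ is fully faithful.
\end{prop}

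The proof of the second claim computes a weighted limit as an ordinary limit over the total category of the weight; cf.~\cite[Theorem D]{Ro}.

\begin{proof}
Let $E$ have rank $\beta\ge\alpha$. By Proposition~\ref{filtered}, the value at $E$ of the Kan extension is $(E\times_{\cC}\cC_{<\alpha})_{/d}$. Both $E\times_{\cC}\cC_{<\alpha}\to\cC_{<\alpha}$ and $E\to\cC_\beta$ are left fibrations over full subcategories containing $d$. So the fiber of $E$ over $d$ includes by a weak equivalence both into this value and into $E_{/d}$. This proves the first claim.

Now fix $d$ in $\cC_{<\alpha}$ and $d'$ in $\cC$. Let $\cD_\alpha$ be the category of pairs $(E,\sigma)$, with $E$ in $\cP_\alpha$ and $\sigma\colon\Delta[n]\to E_{/d}$. A morphism consists of a morphism $E\to E'$ and a compatible injection $[n]\to[n']$. The projection $\cD_\alpha\to\cP_\alpha$ is an opfibration whose fiber over $E$ is naturally weakly equivalent to $E_{/d}$. Writing $F(E,\sigma):=\rho(d')(E)$, we deduce from the first claim that
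\[\Map(\rho(d),\rho(d'))\simeq\lim{}_{\cD_\alpha}F,\]
and that the restriction $\lim_{\cD_{\alpha'}}F\to\lim_{\cD_\alpha}F$ is an equivalence for $\alpha'>\alpha$.

Let $x_0$ be an object of $\cD_\alpha$ given by a probe with an initial vertex over $d$, together with that vertex and the identity of $d$. The composite of $\rho$ with $\ev_{x_0}\colon\lim_{\cD_\alpha}F\to F(x_0)$ is the identity of $\Map_{\cC}(d,d')$. It is thus enough to show that $\ev_{x_0}$ is an equivalence.

A simplex $\sigma$ consists of a map $\Delta[n]\to E$ and a compatible map $\Delta[n]\star\Delta[0]\to\cC$ with last vertex $d$. Put
\[E^\sigma:=E\amalg_{\Delta[n]}(\Delta[n]\star\Delta[0]).\]
This construction takes morphisms of $\cD_\alpha$ to monomorphisms over $\cC_\alpha$. It comes with natural maps $E\to E^\sigma\leftarrow\{d\}$, of which the first is a covariant equivalence.

Let $U\mapsto\widetilde U$ be the replacement by a left fibration over $\cC_\alpha$ given by the small object argument. It preserves monomorphisms and the bound $|U|\le\chi_\alpha$. For $U=E^\sigma$ or $U=\{d\}$, the product $\widetilde U\times T_\alpha$ is a probe of rank $\alpha$, and it contains $U$ once we fix a vertex of $T_\alpha$. Define $\Phi(E,\sigma)$ to be $\widetilde{E^\sigma}\times T_\alpha$, equipped with the simplex $\Delta[n]\star\Delta[0]$ and its degenerate cone to $d$. Define $x$ to be $\widetilde{\{d\}}\times T_\alpha$, equipped with the vertex $d$ and the identity. We obtain natural transformations
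\[\mathrm{incl}\Rightarrow\Phi\Leftarrow\mathrm{const}_x\]
of functors $\cD_\alpha\to\cD_{\alpha'}$, and $F$ inverts the first one. Consider the map
\[s\colon F(x)\to\lim{}_{\cD_\alpha}F\Phi\simeq\lim{}_{\cD_\alpha}F.\]
The restriction $\lim_{\cD_{\alpha'}}F\to\lim_{\cD_\alpha}F$ is homotopic to $s\circ\ev_x$, so $s$ has a right inverse. The composite $\ev_{x_0}\circ s$ is an equivalence, because $x\to\Phi(x_0)$ is a covariant equivalence. So $s$ is an equivalence, and then so is $\ev_{x_0}$.
\end{proof}

\subsection{The category of separated diagrams}

\begin{defn}
A $\cV$-valued functor on $\cP$ or on $\cP_\alpha$ is \emph{separated} if it sends all morphisms to monomorphisms. Let $\cB_\alpha$ be the $\cV$-category of separated functors $\cP\to\cV$ that are left Kan extensions of their restrictions to $\cP_\alpha$, and let $\cB:=\bigcup_\alpha\cB_\alpha$. Fibrations and trivial fibrations in $\cB$ are defined objectwise, and cofibrations by the left lifting property against trivial fibrations.
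\end{defn}

The representable functors $h_E:=\cP(E,-)$ are separated, since all maps of $\cP$ are monomorphisms. We give $\cV^{\cP_\alpha}$ the projective model structure, which is left proper and simplicial.

\begin{prop}\label{base}
\begin{enumerate}
\item Restriction identifies $\cB_\alpha$ with the category of separated functors on $\cP_\alpha$. It is locally presentable, and it is $\cV$-coreflective in $\cB$.
\item The category $\cB$ is locally small, and is closed under small objectwise limits and cotensors.
\item The target of a projective cofibration of $\cV^{\cP_\alpha}$ with separated source is separated.
\item A map of $\cB_\alpha$ is a cofibration, a fibration or a trivial fibration if and only if it is so in $\cV^{\cP_\alpha}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{filtered}, left Kan extension from $\cP_\alpha$ is computed by $\alpha$-filtered colimits. It therefore preserves separated functors, fibrations, weak equivalences, and $\alpha$-small limits and cotensors. The separated functors are closed in $\cV^{\cP_\alpha}$ under limits and filtered colimits, so they form a locally presentable category \cite[Theorem 2.48]{AR}. This gives (1) and (2). Attaching a projective cell amounts, in each simplicial degree, to taking a coproduct with copies of a representable functor. Since separated functors are closed under retracts and filtered colimits, (3) follows. Part (4) is clear for fibrations and trivial fibrations, and follows for cofibrations from (3) and the retract argument.
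\end{proof}

\begin{defn}
An object $Z$ of $\cB$ is \emph{local} if it is fibrant and $Z^G\simeq\rho(d)$ in $\Fun(\cP,\cS)$ for some $d$. Let $\cA$ be the simplicial category of cofibrant local objects.
\end{defn}

The terminal object is local, since $\cC$ has a terminal object.

\begin{prop}\label{A}
There is an equivalence $\mathfrak N[\cA]\simeq\cC$, under which $\Map(h_E,-)$ is corepresented by $\pi E$.
\end{prop}

\begin{proof}
By Proposition~\ref{V} and \cite[Proposition 4.2.4.4]{HTT}, taking fixed points identifies the homotopy coherent nerve of the bifibrant objects of $\cV^{\cP_\alpha}$ with $\Fun(\cP_\alpha,\cS)$. These objects are separated, and their strict left Kan extensions are homotopy left Kan extensions. So $Z\mapsto Z^G$ is a fully faithful functor $\mathfrak N[\cA]\to\Fun(\cP,\cS)$. By Proposition~\ref{ff}, it has the same essential image as the fully faithful functor $\rho$. The last claim holds because $\Map(h_E,Z)=Z(E)^G$.
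\end{proof}

\section{The model category}

We now enlarge $\cB$. We first describe how to attach generators in general, and what the weak equivalences are in the resulting categories. We then choose the generators so that every map acquires a factorization, and verify the hypotheses of Theorem~\ref{criterion}.

\subsection{Attaching generators}

\begin{const}\label{attach}
We define recursively $\cV$-categories $\cN_\beta$, each with three classes of maps, starting from $\cN_0:=\cB$. The passage from $\cN_i$ to $\cN_{i+1}$ depends on an \emph{attaching datum}, which consists of
\begin{itemize}
\item an uncountable regular cardinal $\lambda_i$ and a cofibrant object $P_i$ of $\cN_i$, and
\item an inverse tower $(B_{i,\gamma})_{\gamma<\lambda_i}$ under $P_i$, such that the maps $P_i\to B_{i,\gamma}$ are cofibrations and the transition maps are Reedy fibrations.
\end{itemize}
Given such a datum, we put
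\[L_iX:=\colim_{\gamma<\lambda_i}\Hom(B_{i,\gamma},X)\quad\text{and}\quad M_iX:=\Hom(P_i,X).\]
An object of $\cN_{i+1}$ is an object $X$ of $\cN_i$ together with a factorization
\[L_iX\rightarrowtail X(i)\to M_iX\]
in $\cV$ of the canonical map, \emph{in which the first map is a monomorphism}. The hom object is the subobject of $\Hom_{\cN_i}(X,Y)\times Y(i)^{X(i)}$ of pairs compatible with the factorizations. At a limit ordinal we take the inverse limit along the restriction functors.

An object $X$ of $\cN_\beta$ thus has a \emph{base} $X_b$ in $\cB$ and components $X(i)$ for $i<\beta$. A map $f\colon X\to Y$ is a \emph{cofibration} if $f_b$ is one and all the maps
\[\ell_if\colon X(i)\amalg_{L_iX}L_iY\to Y(i)\]
are monomorphisms. It is a \emph{Reedy fibration} if $f_b$ and all the maps
\[m_if\colon X(i)\to Y(i)\times_{M_iY}M_iX\]
are fibrations, and it is a \emph{trivial fibration} if they are all trivial fibrations.
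\end{const}

For $\beta\le\beta'$, the restriction $\cN_{\beta'}\to\cN_\beta$ has a fully faithful left $\cV$-adjoint, the \emph{free extension}, obtained by setting $X(i):=L_iX$ for $\beta\le i<\beta'$. We use it to regard $\cN_\beta$ as a full subcategory of $\cN_{\beta'}$. The monomorphism condition says that the counit of this adjunction is a cofibration. In particular, $X_b\to X$ is always a cofibration.

\begin{prop}\label{N}
The following hold for every $\beta<\kappa$.
\begin{enumerate}
\item The category $\cN_\beta$ is locally small, and has small limits and cotensors, computed componentwise.
\item For $\alpha$ large enough, the full subcategory $\cN_{\beta,\alpha}$ of objects with base in $\cB_\alpha$ is locally presentable and $\cV$-coreflective. The category $\cN_\beta$ has small colimits and tensors.
\item Cofibrations and trivial fibrations form a weak factorization system, and any such factorization of the restriction of a map to an earlier $\cN_i$ extends to one in $\cN_\beta$. If $j$ is a cofibration and $p$ is a Reedy fibration, then $\lHom(j,p)$ is a fibration, which is trivial if $p$ is.
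\item For $i<\beta$ there is a cofibration $a_i\colon P_i\to A_i$ in $\cN_{i+1}$ with $\Hom(A_i,X)\cong X(i)$ and $\lHom(a_i,p)\cong m_ip$. The cofibrations are generated by the Leibniz tensors of the maps $\varnothing\to h_E$ and $a_i$ with monomorphisms of $\cV$.
\item Trivial fibrations are componentwise trivial fibrations, and Reedy fibrations are epimorphisms.
\item The free extension from an earlier $\cN_\delta$ preserves the three classes of maps. It preserves $\lambda$-small limits and cotensors if $\lambda\le\lambda_i$ for all $\delta\le i<\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $\beta$.

(1) By (5) for $\cN_i$, the transition maps of the tower $B_{i,\gamma}$ are epimorphisms. Since $\cN_i$ is cotensored, $L_iX$ is then the \emph{union} of the objects $\Hom(B_{i,\gamma},X)$. Consequently, the comparison maps $L_i(\lim X_s)\to\lim L_iX_s$ and $L_i(X^K)\to(L_iX)^K$ are monomorphisms, whatever the size of the limit or of $K$. So componentwise limits and cotensors satisfy the monomorphism condition.

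(2) Take $\alpha$ such that all $P_i$ and $B_{i,\gamma}$ with $i<\beta$ have base in $\cB_\alpha$. Replacing $X_b$ by its coreflection into $\cB_\alpha$ does not change $L_iX$ or $M_iX$, by induction on $i$. Keeping the components $X(i)$, we obtain the coreflection.

The category $\cN_{\beta,\alpha}$ is obtained from $\cB_\alpha$ by Construction~\ref{attach}, so it is complete and cotensored as in (1). Each successor step is a combination of inserters, an equifier and an inverter of accessible functors, and each limit step is a limit of a continuous tower of accessible isofibrations. Since accessible categories are closed under such limits \cite[Theorem 5.1.6]{MP}, the category $\cN_{\beta,\alpha}$ is accessible, and hence locally presentable. Its cotensor functors are accessible and preserve limits, so it has tensors. Colimits and tensors in $\cN_\beta$ are computed in these coreflective subcategories.

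(3) Lifts and factorizations are constructed one component at a time, as for Reedy diagrams. Given a factorization through $Z$ in $\cN_i$, we define $Z(i)$ by factoring
\[X(i)\amalg_{L_iX}L_iZ\to Y(i)\times_{M_iY}M_iZ\]
as a monomorphism followed by a trivial fibration. The map from $L_iZ$ to the left-hand side is a pushout of the monomorphism $L_iX\to X(i)$, so $L_iZ\to Z(i)$ is a monomorphism, as required. Since $m_i$ commutes with Leibniz cotensors, the Leibniz cotensor of a Reedy fibration with a monomorphism of $\cV$ is a trivial fibration as soon as one of the two is trivial. The last claim follows by adjunction.

(4) Let $A_i$ be the object $P_i$ with the new component $A_i(i):=L_iP_i\amalg\ast$, where $\ast$ goes to the identity in $M_iP_i$. The two formulas are immediate. They show that the trivial fibrations are detected by the stated maps, and we conclude by the small object argument in $\cN_{\beta,\alpha}$.

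(5) The objects $A_i$ are cofibrant, so by (3) and (4) a Reedy fibration or trivial fibration is one componentwise. Fibrations of $\cV$ are surjective.

(6) For the free extension of a map $f$, the new map $\ell_if$ is invertible, and
\[m_if\cong\colim_{\gamma<\lambda_i}\lHom(P_i\to B_{i,\gamma},f).\tag{$*$}\]
The first claim follows from (3). The second holds because $L_i$ preserves $\lambda_i$-small limits and cotensors.
\end{proof}

\subsection{Weak equivalences}
By a local object of $\cN_\beta$ we always mean the free extension of a local object of $\cB$. Local objects are Reedy fibrant, and fibrations of $\cB$ between them are Reedy fibrations; we call the latter \emph{local fibrations}.

\begin{defn}
A \emph{cofibrant replacement} of $X$ is a trivial fibration $X'\to X$ with cofibrant source. A map $X\to Y$ of $\cN_\beta$ is a \emph{weak equivalence} if, for a lift $X'\to Y'$ to cofibrant replacements, the map $\Map(Y',Z)\to\Map(X',Z)$ is a weak equivalence for every local $Z$.
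\end{defn}

By Proposition~\ref{N}(3), lifts to cofibrant replacements are unique up to simplicial homotopy, so the choices are immaterial. The weak equivalences satisfy the two-out-of-six property, are closed under retracts, and contain the trivial fibrations. They are preserved and reflected by free extension.

To handle objects that are not cofibrant we use the following invariance property. Given a commutative square from $j$ to $p$, we write $\Lift(j,p)$ for the simplicial set of its diagonal fillers.

\begin{lem}\label{descent}
Let $j'\colon X'\to Y'$ and $j\colon X\to Y$ be cofibrations, and let $j'\to j$ be a square whose maps $X'\to X$ and $Y'\to Y$ are trivial fibrations. For any square from $j$ to a Reedy fibration $p$, the map $\Lift(j,p)\to\Lift(j',p)$ is a weak equivalence of Kan complexes.
\end{lem}

\begin{proof}
The analogous statement holds in any left proper simplicial model category, for a fibration $p$, as soon as $X'\to X$ and $Y'\to Y$ are weak equivalences. Indeed, $X\amalg_{X'}Y'\to Y$ is then a weak equivalence between cofibrant objects in the category of objects under $X$ and over the target of $p$, in which the source of $p$ is fibrant. Applied to $\cV^{\cP_\alpha}$, this proves the case $\beta=0$.

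The restriction map from the lifts in $\cN_{i+1}$ to the lifts in $\cN_i$ is a Kan fibration, whose fibers are spaces $\Lift(\ell_ij,m_ip)$ formed in $\cV$. The functor $L_i$ preserves trivial fibrations, because the $B_{i,\gamma}$ are cofibrant. By Proposition~\ref{N}(5) and the gluing lemma, $\ell_ij'\to\ell_ij$ is a weak equivalence on sources and on targets. So the first paragraph shows that the comparison map is a weak equivalence on these fibers. We conclude by induction, using at limit ordinals that the spaces of lifts form continuous towers of Kan fibrations.
\end{proof}

\begin{defn}
A cofibrant object $X$ is \emph{typed} if it admits a weak equivalence to an object of $\cA$. We say that $\cN_\beta$ is \emph{typed} if all its cofibrant objects are.
\end{defn}

Every local object has a cofibrant replacement in $\cA$. Hence $X$ is typed if and only if the functor $\Map(X,-)$ is corepresentable on $\mathfrak N[\cA]\simeq\cC$.

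\begin{lem}\label{typed}
If $A_i$ is typed for every $i<\beta$, then $\cN_\beta$ is typed.
\end{lem}

\begin{proof}
The objects $h_E$ are typed by Proposition~\ref{A}, and the $P_i$ are typed by induction on $\beta$. For $K$ in $\cV$, $X$ cofibrant and $Z$ local, we have $\Map(K\otimes X,Z)\simeq\Map(X,Z)^{K^G}$, because $K^G\to K$ is a trivial cofibration. By Proposition~\ref{N}(4), for any cofibrant $X$ the functor $\Map(X,-)$ is therefore obtained from corepresentable functors by small limits and retracts. It is corepresentable since $\cC$ is cocomplete.
\end{proof}

\begin{lem}\label{localfact}
If $\cN_\beta$ is typed, every map $g\colon X\to R$ to a local object factors as a weak equivalence followed by a local fibration. In particular, every object admits a weak equivalence to a local object.
\end{lem}

\begin{proof}
We first note that, if $k$ is a cofibration and a weak equivalence between cofibrant objects, then $\Hom(k,Z)$ is a trivial fibration for every local $Z$. By two-out-of-three, $\lHom(k,p)$ is then a trivial fibration for every local fibration $p$.

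Let $X'\to X$ be a cofibrant replacement. Choose a weak equivalence from $X'$ to an object $Z$ of $\cA$, and factor it as a cofibration $X'\to Q$ followed by a trivial fibration $Q\to Z$. Then $Q_b\to Z$ is a trivial fibration as well. So $Q_b$ is local, and both $X'\to Q$ and $Q_b\to Q$ are maps $k$ as above. Extend $X'\to X\to R$ to a map $Q\to R$.

In $\cV^{\cP_\alpha}$, for $\alpha$ large, factor the induced map on bases as a trivial cofibration followed by a fibration,
\[X_b\amalg_{X'_b}Q_b\to R'\xrightarrow{\ p\ }R.\]
The map $X_b\to R'$ is a projective cofibration, so $R'$ lies in $\cB_\alpha$. By left properness, $Q_b\to R'$ is an objectwise weak equivalence. Hence $R'$ is local and $p$ is a local fibration. Moreover, $Q_b\to R'$ lifts to a homotopy equivalence between cofibrant replacements, so it is a weak equivalence of $\cN_\beta$. Extend it to a map $Q\to R'$ over $R$, which is again a weak equivalence.

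The weak equivalence $X'\to Q\to R'$ is a vertex of $\Lift(X'_b\to X',p)$. By Lemma~\ref{descent}, it is homotopic to the restriction of a vertex $X\to R'$ of $\Lift(X_b\to X,p)$. This vertex is a weak equivalence whose composite with $p$ is $g$. For the last claim, take $R$ to be the terminal object.
\end{proof}

\subsection{Factoring a map}
We now show that countably many new generators suffice to factor any given map.

\begin{defn}
A \emph{local tower} of length $\lambda$ is an inverse tower $(Y_\gamma)_{\gamma<\lambda}$ such that each $Y_{\gamma+1}\to Y_\gamma$ is a pullback of a local fibration, and $Y_\gamma=\lim_{\delta<\gamma}Y_\delta$ for each limit ordinal $\gamma$.
\end{defn}

\begin{prop}\label{closure}
Let $\cN_\beta$ be typed, let $f\colon X\to Y$ be a map in it, and let $\lambda$ be an uncountable regular cardinal. There exist
\begin{itemize}
\item a local tower $(Y_\gamma)_{\gamma<\lambda}$ under $X$ in $\cN_\beta$, starting with $f\colon X\to Y_0=Y$, and
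\item attaching data with $\lambda_i=\lambda$, for $\beta\le i<\beta+\omega$,
\end{itemize}
such that $\cN_{\beta+\omega}$ is typed, and the map from $X$ to the limit of the tower in $\cN_{\beta+\omega}$ is a weak equivalence.
\end{prop}

\begin{proof}
\emph{The tower.} Given $X\to Y_\gamma$, use Lemma~\ref{localfact} to choose a weak equivalence $Y_\gamma\to R_\gamma$ to a local object, and to factor $X\to R_\gamma$ as a weak equivalence $X\to R'_\gamma$ followed by a local fibration. Put $Y_{\gamma+1}:=Y_\gamma\times_{R_\gamma}R'_\gamma$, and take limits at limit ordinals.

By Proposition~\ref{N}(6), this will remain a local tower in $\cN_{\beta+n}$ for all $n\le\omega$. We denote by $Y^n$ its limit in $\cN_{\beta+n}$. Restriction preserves limits, so the objects $Y^n$ restrict to one another.

\emph{The attaching data.} We construct cofibrant replacements $P^n\to Y^n$ in $\cN_{\beta+n}$ that restrict to one another. Choose $P^0$ arbitrarily. Choose also a cofibrant replacement $X'\to X$ in $\cN_\beta$, and a lift $X'\to P^0$ of $X\to Y^0$.

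Given $P^n$, define $B_\gamma$ by recursion on $\gamma<\lambda$, by factoring
\[P^n\to Y_\gamma\times_{\lim_{\delta<\gamma}Y_\delta}\lim{}_{\delta<\gamma}B_\delta\]
in $\cN_{\beta+n}$ as a cofibration $P^n\to B_\gamma$ followed by a trivial fibration. Then each $B_\gamma\to Y_\gamma$ is a trivial fibration. For $\gamma>0$ the map $Y_\gamma\to\lim_{\delta<\gamma}Y_\delta$ is a Reedy fibration, and hence so is $B_\gamma\to\lim_{\delta<\gamma}B_\delta$. It follows that all transition maps of the tower $B_\gamma$ are Reedy fibrations. We take $P^n$ and this tower as the attaching datum of index $\beta+n$, and we write $A^n:=A_{\beta+n}$.

The identities of the $B_\gamma$ define a cone $A^n\to B_\gamma$ under $P^n$ in $\cN_{\beta+n+1}$, and hence a map $A^n\to Y^{n+1}$. By Proposition~\ref{N}(3), we can extend $P^n\to Y^n$ to a cofibrant replacement $P^{n+1}\to Y^{n+1}$. Lifting $P^n\to A^n$ against it, we factor the counit, which is a cofibration, as
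\[P^n\to A^n\to P^{n+1}.\]
This completes the recursion. The objects $P^n$ assemble to a cofibrant replacement $P^\omega\to Y^\omega$.

\emph{The map $X'\to A^n$ is a weak equivalence.} For $Z$ local we have $\Map(A^n,Z)\cong\colim_\gamma\Map(B_\gamma,Z)$. Fix $\gamma$. Factor $B_{\gamma+1}\to R'_\gamma$ through an object $Q'$, and then $B_\gamma\amalg_{B_{\gamma+1}}Q'\to R_\gamma$ through an object $Q$, each time as a cofibration followed by a trivial fibration. The maps $B_\gamma\to Q$ and $X'\to Q'$ are weak equivalences between cofibrant objects. So, over $\Map(X',Z)$, the transition map factors as
\[\Map(B_\gamma,Z)\xleftarrow{\ \simeq\ }\Map(Q,Z)\to\Map(Q',Z)\to\Map(B_{\gamma+1},Z),\]
where $\Map(Q',Z)\to\Map(X',Z)$ is a weak equivalence. On homotopy fibers over any vertex of $\Map(X',Z)$, each transition map therefore factors through a contractible space. The filtered colimit of these homotopy fibers is contractible, which proves the claim.

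\emph{Conclusion.} Since $X'$ is typed, so is each $A^n$, and $\cN_{\beta+\omega}$ is typed by Lemma~\ref{typed}. For $Z$ local, $\Map(P^\omega,Z)$ is the limit of the tower of Kan fibrations $\Map(P^n,Z)$. This tower is interleaved with the tower $\Map(A^n,Z)$, whose terms all map to $\Map(X',Z)$ by compatible weak equivalences. So $X'\to P^\omega$ is a weak equivalence, and hence so is $X\to Y^\omega$.
\end{proof}

\subsection{The model structure}

\begin{const}\label{M}
Fix a surjection $\kappa\to\kappa\times\kappa$, $\xi\mapsto(\xi',\xi'')$, with $\xi'\le\xi$. We construct typed categories $\cN_{\omega\cdot\xi}$ by recursion on $\xi<\kappa$, and list the maps of each of them by the ordinals below $\kappa$ as soon as it is built. To pass from $\xi$ to $\xi+1$, we apply Proposition~\ref{closure} in $\cN_{\omega\cdot\xi}$, with $\lambda=\aleph_{\xi+1}$, to the map numbered $\xi''$ of $\cN_{\omega\cdot\xi'}$. For $\xi=0$ and for limit $\xi$, the category is typed by Lemma~\ref{typed}. We put
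\[\cM:=\bigcup_{\beta<\kappa}\cN_\beta,\]
the union being taken along free extensions. Cofibrations, trivial fibrations and weak equivalences of $\cM$ are those of the categories $\cN_\beta$. A \emph{fibration} is a map with the right lifting property against all cofibrations that are weak equivalences.
\end{const}

\begin{thm}\label{model}
The category $\cM$ is a simplicial model category, and $\mathfrak N[\cM^\circ]\simeq\cC$.
\end{thm}

\begin{proof}
Every small diagram in $\cM$ lies in some $\cN_\beta$, and the cardinals $\lambda_i$ tend to $\kappa$. By Proposition~\ref{N}, the category $\cM$ is therefore locally small, complete, cocomplete, tensored and cotensored, with limits computed componentwise. Cofibrations and trivial fibrations form a weak factorization system, and the Leibniz tensor of a cofibration with a monomorphism of $\cV$ is a cofibration.

We claim that the following are equivalent for a cofibration $j\colon X\to Y$:
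\begin{itemize}
\item[(i)] $j$ is a weak equivalence;
\item[(ii)] the fibration $\Hom(j,Z)$ is trivial for every local $Z$;
\item[(iii)] $j$ has the left lifting property against all local fibrations.
\end{itemize}
Assume (i), and lift $j$ to a cofibration $j'$ between cofibrant replacements. The fibers of $\Map(j',Z)$ are contractible, and so are those of $\Map(j,Z)$ by Lemma~\ref{descent}. This gives (ii). Next, (ii) implies (iii) by two-out-of-three. Assume (iii). By Lemma~\ref{localfact}, choose a weak equivalence $Y\to R$ to a local object, and factor $X\to R$ as a weak equivalence $X\to R'$ followed by a local fibration. A lift yields maps $X\to Y\to R'\to R$, and (i) follows by two-out-of-six.

In particular, local fibrations are fibrations. Let $f\colon X\to Y$ be any map, and suppose that it is treated at step $\xi$ of Construction~\ref{M}, with $\lambda=\aleph_{\xi+1}$. All attaching data chosen at later steps have $\lambda_i>\lambda$. So the local tower remains one in $\cM$, and $Y^\omega$ remains its limit. Thus $Y^\omega\to Y$ is a fibration, while $X\to Y^\omega$ is a weak equivalence. Factoring the latter as a cofibration followed by a trivial fibration, we obtain the second factorization of $f$.

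A trivial fibration is both a fibration and a weak equivalence, and the converse follows by the retract argument. Hence $\cM$ is a model category. It is simplicial, because $j\ltens u$ satisfies (ii) whenever the cofibration $j$ does, or the monomorphism $u$ is a weak equivalence.

Finally, $\cA$ is a full simplicial subcategory of $\cM^\circ$. Every object of $\cM^\circ$ is typed, and so is homotopy equivalent to an object of $\cA$. We conclude by Proposition~\ref{A}.
\end{proof}

\subsection{Functoriality of the factorizations}
It remains to verify the two hypotheses of Theorem~\ref{criterion}. The first is the reason for the monomorphism conditions imposed throughout.

\begin{prop}\label{wellpowered}
The category $\cM$ is regularly well-powered.
\end{prop}

\begin{proof}
Let $X$ lie in $\cN_{\beta,\alpha}$, and let $X'$ be the equalizer of two maps $X\rightrightarrows Y$, where $Y$ is any object of $\cM$. Every simplex of $X_b(E)$ is the image of a simplex $x$ of some $X_b(E')$ with $E'$ in $\cP_\alpha$. Since $Y_b$ is separated, the image lies in $X'_b$ if and only if $x$ does. So $X'_b$ is determined by its values on $\cP_\alpha$.

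For $i\ge\beta$ we have $X(i)=L_iX$, and $L_iY\to Y(i)$ is a monomorphism. So $X'(i)$ is the equalizer of $L_iX\rightrightarrows L_iY$, which is $L_iX'$. Hence $X'$ is determined by the subobjects $X'_b(E)\subset X_b(E)$ for $E$ in $\cP_\alpha$ and $X'(i)\subset X(i)$ for $i<\beta$. There is only a small set of such families.
\end{proof}

\begin{prop}\label{enough}
The model category $\cM$ has enough cells.
\end{prop}

\begin{proof}
Fix $(\cJ,\cJ_0)$ and a map $f$ of $\cM^{\cJ}$. Let $\cU'$ be the small set of maps $v\ltens u$ of $\cV^{\cJ}$, where $v$ is a generating cofibration of $\cV$ and $u$ lies in $\cU(\cJ,\cJ_0)$. Choose a regular cardinal $\mu$ such that their sources and targets are $\mu$-presentable. The maps of $\cV^{\cJ}$ that lift against $\cU'$ are then closed under $\mu$-filtered colimits.

Choose $\beta$ and $\alpha\ge\mu$ such that $f$ takes values in the locally presentable category $\cN_{\beta,\alpha}$, and $\lambda_i\ge\mu$ for all $i\ge\beta$. Apply the small object argument in $(\cN_{\beta,\alpha})^{\cJ}$ to the cells $(k\ltens v)\ltens u$, where $k$ is either $\varnothing\to h_E$ with $E$ in $\cP_\alpha$, or $a_i$ with $i<\beta$. This factors $f$ as a $(\cJ,\cJ_0)$-complex followed by a map $p$.

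Call a map $k$ of $\cM$ \emph{good} if the map $\lHom(k,p)$ of $\cV^{\cJ}$ lifts against $\cU'$. Good maps are closed under pushouts, transfinite composites, retracts, and Leibniz tensors with monomorphisms of $\cV$. The maps $k$ just used are good by construction. For an arbitrary probe $E$, the map $p_b(E)$ is an $\alpha$-filtered colimit of maps $p_b(E')$ with $E'$ in $\cP_\alpha$, so $\varnothing\to h_E$ is good.

We show by induction on $i\ge\beta$ that $a_i$ is good. By the inductive hypothesis and Proposition~\ref{N}(4), all cofibrations of $\cN_i$ are good, and in particular so are the maps $P_i\to B_{i,\gamma}$. By $(*)$, the map $\lHom(a_i,p)$ is the $\lambda_i$-filtered colimit of the maps $\lHom(P_i\to B_{i,\gamma},p)$. So $a_i$ is good.

Hence every cofibration of $\cM$ is good. Taking $v$ to be $\varnothing\to\ast$ and using Remark~\ref{generators}, we conclude that $p$ lifts against all $(\cJ,\cJ_0)$-cells.
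\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
For a quasi-category $\cC$, the following are equivalent.
\begin{enumerate}
\item $\cC$ is locally small, complete and cocomplete.
\item $\cC$ is presented by a regularly well-powered simplicial model category with functorial factorizations.
\item $\cC$ is presented by a model category with functorial factorizations.
\end{enumerate}
In particular, every model category presents the same quasi-category as a simplicial model category with functorial factorizations.
\end{thm}

\begin{proof}
Assume (1). By Theorem~\ref{model} and Propositions~\ref{wellpowered} and~\ref{enough}, $\cC$ is presented by a model category to which Theorem~\ref{criterion} applies. This gives (2), which implies (3). The localization of any model category, with or without functorial factorizations, is locally small by \cite{DK}, and has all small limits and colimits by \cite[\S2]{BHH}. This shows that (3) implies (1), and proves the last claim.
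\end{proof}

\appendix
\stepcounter{section}
\section*{Appendix: Injective fibrations without functoriality}

In this section we prove Proposition~\ref{injective}, for an arbitrary simplicial model category $\cM$. As in the work of Chach\'olski and Scherer \cite{CS}, the idea is to replace $\cJ$ by a category of strings, over which factorizations can be chosen one object at a time.

\begin{notn}
For a small category $\cJ$, let $\Sigma\cJ$ be the category whose objects are the functors $\sigma\colon[n]\to\cJ$, and whose morphisms $\sigma\to\sigma'$ are the monotone injections $\theta\colon[n']\to[n]$ with $\sigma\theta=\sigma'$. It is an inverse category, and $\sigma\mapsto\sigma(0)$ defines a functor $\epsilon\colon\Sigma\cJ\to\cJ$.
\end{notn}

\begin{proof}[Proof of Proposition~\ref{injective}]
Let $X\to Y$ be a map of $\cM^{\cJ}$. By induction on the length of strings, factor $\epsilon^*X\to\epsilon^*Y$ as an objectwise trivial cofibration $\epsilon^*X\to E$ followed by a map whose relative matching maps are fibrations. The latter is an injective fibration, since $\Sigma\cJ$ is inverse. Put
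\[Z:=Y\times_{\epsilon_*\epsilon^*Y}\epsilon_*E.\]
The functor $\epsilon^*$ preserves objectwise trivial cofibrations, so $Z\to Y$ is an injective fibration. It remains to show that $X(x)\to Z(x)$ is a weak equivalence for each $x$ in $\cJ$.

The comma category $x/\epsilon$ is $\cD:=\Sigma(x/\cJ)$, and $Z(x)$ is the limit in $\cM/Y(x)$ of the diagram
\[\sigma\mapsto Y(x)\times_{Y(\sigma(0))}E(\sigma)\]
on $\cD$. This diagram is Reedy fibrant, as its matching maps are pullbacks of the relative matching maps of $E\to\epsilon^*Y$. Let $o$ be the string consisting of the initial object $\id_x$ alone. Since $X(x)\to E(o)$ is a weak equivalence, it is enough to show that the projection $Z(x)\to E(o)$ is one.

Mapping a cofibrant object of $\cM/Y(x)$ into the diagram, we obtain a Reedy fibrant diagram $F\colon\cD\to\sset$, and we must show that $\ev_o\colon\holim F\to F(o)$ is a weak equivalence. The functor $F$ inverts every morphism $\sigma\to\sigma'$ for which $\sigma(0)\to\sigma'(0)$ is an identity. Indeed, $E(\sigma)\to E(\sigma')$ is then a weak equivalence between fibrant objects of $\cM/Y(\sigma(0))$, and such maps are preserved by base change.

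Let $c\colon\cD\to\cD$ prepend $\id_x$ to a string. There are natural transformations
\[\id_{\cD}\Leftarrow c\Rightarrow\mathrm{const}_o,\]
and $F$ inverts the second one. Consider the map
\[s\colon F(o)\to\holim_{\cD}\mathrm{const}_{F(o)}\simeq\holim Fc\to\holim F.\]
The identity of $\holim F$ is homotopic to the restriction along $c$ followed by the last map, and hence to $s\circ\ev_o$. The composite $\ev_o\circ s$ is the zigzag $F(o)\leftarrow F(co)\to F(o)$, in which both maps are weak equivalences. So $\ev_o$ has both a left and a right homotopy inverse, as desired.
\end{proof}

\end{document}
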